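\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\title{Jarn\'{\i}k's identity and the joint spectrum \\ of uniform Diophantine exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{classic}{Theorem}
\renewcommand{\theclassic}{\Alph{classic}}

\renewcommand{\phi}{\varphi}
\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
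\newcommand{\tr}[1]{{#1}^\intercal}

\begin{document}

\maketitle

\begin{abstract}
  We find the joint spectrum of all $m+n-1$ uniform Diophantine exponents of a system of $n$ linear forms in $m$ variables, for arbitrary $m$ and $n$. It is described by one convexity condition in the plane, which for $m+n=3$ is Jarn\'{\i}k's identity. In particular, German's inequalities between the uniform exponents of a matrix and of its transpose are best possible in all dimensions.
\end{abstract}


\section{Introduction}

Our subject is the transference principle for uniform Diophantine approximation. Mahler's theorem \cite{mahler}, refined by German and Evdokimov \cite{german_evdokimov}, relates the integer points of a parallelepiped to those of the dual parallelepiped. Applied separately to members of a one-parameter family, it gives the inequalities of Khintchine \cite{khintchine} and Dyson \cite{dyson}. More can be said when \emph{every} member of the family contains a nonzero integer point. We determine, at the level of exponents, exactly how much more.

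Let $\Theta$ be a real matrix with $n$ rows and $m$ columns, put $d=m+n$, and let $|\cdot|$ denote the sup-norm. The \emph{uniform exponent} $\hat\omega(\Theta)$ is the supremum of those $\gamma$ for which the system
\[ |\vec x|\leq t,\qquad|\Theta\vec x-\vec y|\leq t^{-\gamma} \]
has a nonzero solution $(\vec x,\vec y)\in\Z^m\times\Z^n$ for all large $t$. By Dirichlet's theorem $\hat\omega(\Theta)\geq m/n$. The dual problem is the same problem for the transposed matrix $\tr\Theta$. In the smallest nontrivial dimension each of the two exponents determines the other \cite{jarnik}.

\begin{classic}[V.\,Jarn\'{\i}k, 1938] \label{t:jarnik}
  Let $\Theta=(\theta_1\ \theta_2)$, where $1,\theta_1,\theta_2$ are linearly independent over $\Q$. Then
  \[ \hat\omega(\Theta)^{-1}+\hat\omega(\tr\Theta)=1. \]
\end{classic}

In higher dimensions Jarn\'{\i}k and Apfelbeck \cite{apfelbeck} obtained inequalities, which were later superseded by the following result \cite{german_MJCNT}.

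\begin{classic}[O.\,N.\,German, 2012] \label{t:german}
  Let $m,n\geq2$, $\gamma=\hat\omega(\Theta)$, $\gamma^\ast=\hat\omega(\tr\Theta)$. Then
  \begin{equation} \label{eq:german}
    \gamma^\ast\geq
    \begin{cases}
      \dfrac{n-1}{m-\gamma}, & \gamma\leq1, \\[3mm]
      \dfrac{n-1/\gamma}{m-1}, & \gamma\geq1,
    \end{cases}
    \qquad\qquad
    \gamma\geq
    \begin{cases}
      \dfrac{m-1}{n-\gamma^\ast}, & \gamma^\ast\leq1, \\[3mm]
      \dfrac{m-1/\gamma^\ast}{n-1}, & \gamma^\ast\geq1.
    \end{cases}
  \end{equation}
\end{classic}

German proved the corresponding inequalities for $\min(m,n)=1$ as well. In that case they were shown to be best possible by Schmidt and Summerer \cite{SS_jarnik} and by Marnat \cite{marnat}. As far as we know, their sharpness for $m,n\geq2$ has been an open question.

The numbers $\hat\omega(\Theta)$ and $\hat\omega(\tr\Theta)$ are the two ends of a chain of $d-1$ uniform exponents, which measure approximation by rational subspaces of dimensions $1,\ldots,d-1$. They were introduced, together with their ordinary counterparts, by Laurent \cite{laurent} for $\min(m,n)=1$ and by German \cite{german_AA} in general. The set of values taken by a tuple of exponents is called its \emph{joint spectrum}. For $\min(m,n)=1$ Roy \cite{roy_spectrum} found the joint spectrum of the $d-1$ ordinary exponents. About the uniform ones less was known. German \cite{german_AA} proved a number of inequalities between them, and Marnat \cite{marnat} showed that for $\min(m,n)=1$, $d\geq4$, they satisfy no algebraic identity. We know of no description of their joint spectrum for any $d\geq4$. It was not even clear that finitely many algebraic inequalities would suffice, as Rivard-Cooke and Roy \cite{rivard_roy} found families of exponents whose spectra are not semialgebraic.

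We describe the joint spectrum of these uniform exponents, and of any subfamily of them, for all $m$ and $n$. We work in the setting of parametric geometry of numbers, which is due to Schmidt and Summerer \cite{SS_parametric}. Its realization theorems \cite{roy_annals,DFSU} suggested our extremal examples. However, the examples turn out to be explicit, and the proofs need only the classical theorems of Minkowski and Mahler.


\section{Uniform exponents and successive minima of \\ parallelepipeds} \label{sec:results}

For $q\geq0$ consider the parallelepiped
\[ \Pi_\Theta(q)=\Big\{ (\vec x,\vec y)\in\R^m\times\R^n \,\Big|\ |\vec x|\leq1,\ |\Theta\vec x-\vec y|\leq e^{-q} \Big\}. \]
Let $L_i(\Theta;q)$ be the logarithm of its $i$-th successive minimum w.r.t. $\Z^d$, and put
\[ F_j(\Theta;q)=L_1(\Theta;q)+\ldots+L_j(\Theta;q). \]
Up to a bounded term, $F_j$ is the logarithm of the first minimum of the $j$-th pseudo-compound parallelepiped for $\Pi_\Theta(q)$. We omit $\Theta$ from the notation when no confusion can arise.

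\begin{definition}
  For $j=1,\ldots,d-1$ put
  \[ a_j(\Theta)=\limsup_{q\to\infty}\frac{F_j(\Theta;q)}{q}\,. \]
\end{definition}

These numbers are the uniform exponents in a convenient normalization. By \cite{german_AA}, the $j$-th uniform exponent $\hat\omega^{(j)}(\Theta)$, called there the exponent of the second type, satisfies
\begin{equation} \label{eq:dictionary}
  a_j(\Theta)=\max(0,j-m)+\frac1{1+\hat\omega^{(j)}(\Theta)}\,,
\end{equation}
and $\hat\omega^{(1)}(\Theta)=\hat\omega(\Theta)$, $\hat\omega^{(d-1)}(\Theta)=\hat\omega(\tr\Theta)$. If $n=1$, then $\hat\omega^{(j)}$ is Laurent's exponent $\hat\omega_{m-j}$ of uniform approximation to the point $\Theta\in\R^m$ by rational affine subspaces of dimension $m-j$ (see also \cite[Proposition 1]{marnat}).

For $a\geq0$ set
\[ \kappa(a)=\max\big(0,\min(a,1-a)\big),\qquad\vartheta(a)=\frac{\kappa(a)}{1-\kappa(a)}\,. \]
The function $\vartheta$ is continuous, takes values in $[0,1]$, and is positive exactly when $0<a<1$.

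Let $J$ be a nonempty subset of $\{1,\ldots,d-1\}$ and let $(a_j)_{j\in J}$ be real numbers with $a_j\geq\max(0,j-m)$. Put $b_j=a_j-j+m$, so that $b_j\geq0$. In the plane with coordinates $(\xi,\eta)$ mark the points $A_0=(0,0)$, $A_d=(d,n)$ and, for each $j\in J$, the points
\[ A_j=(j,a_j),\qquad A_j^+=A_j+\vartheta(a_j)\,(1,a_j),\qquad A_j^-=A_j-\vartheta(b_j)\,(1,1-b_j). \]
Denote the set of all marked points by $\cZ$. A non-vertical line will be called \emph{supporting} if no point of $\cZ$ lies strictly below it.

\begin{definition}
  A tuple $(a_j)_{j\in J}$ with $a_j\geq\max(0,j-m)$ is \emph{admissible} if $a_m\neq0$ in case $m\in J$, and each point $A_j$, $j\in J$, lies on a supporting line.
\end{definition}

In other words, the points $A_j$ must lie on the lower boundary of the convex hull of $\cZ$. Our main result says that there are no other restrictions.

\begin{theorem} \label{t:main}
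  Let $m,n\geq1$ and let $J$ be a nonempty subset of $\{1,\ldots,d-1\}$.
  \begin{enumerate}[\upshape(i)]
    \item If at least one entry of $\Theta$ is irrational, then the tuple $(a_j(\Theta))_{j\in J}$ is admissible.
    \item Let $(a_j)_{j\in J}$ be admissible. Then every nonempty open set of real $n\times m$ matrices contains uncountably many $\Theta$ with algebraically independent entries such that $a_j(\Theta)=a_j$ for all $j\in J$.
  \end{enumerate}
\end{theorem}

Thus the spectrum is the same whether we exclude only the rational matrices or impose any of the usual stronger irrationality conditions.

\begin{remark}
  Let $m=2$, $n=1$, and suppose $\gamma=\hat\omega(\Theta)$ is finite. With $\gamma^\ast=\hat\omega(\tr\Theta)$ we have $A_1^+=(1+1/\gamma,\,1/\gamma)$ and $A_2^-=(2-\gamma^\ast,\,1-\gamma^\ast)$. The supporting lines at $A_1$ and $A_2$ must be $A_0A_1^+$ and $A_2^-A_3$. Both $A_1^+$ and $A_2^-$ lie on the line $\eta=\xi-1$, and admissibility forces them to coincide. This is Theorem \ref{t:jarnik}.
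\end{remark}

The choice $J=\{1,d-1\}$ settles the question about Theorem \ref{t:german}.

\begin{theorem} \label{t:pair}
  Let $m,n\geq2$. The joint spectrum of $\big(\hat\omega(\Theta),\hat\omega(\tr\Theta)\big)$ consists precisely of the pairs $(\gamma,\gamma^\ast)\in[m/n,\infty]\times[n/m,\infty]$ satisfying \eqref{eq:german}. For every $\gamma\in[m/n,\infty]$ equality is attained in the first inequality of \eqref{eq:german}.
\end{theorem}

For points of $\R^3$ we get the following complete counterpart of Jarn\'{\i}k's identity. For brevity we state it for finite exponents. The ranges imposed on $w_0,w_1,w_2$ are the well-known a priori ones.

\begin{theorem} \label{t:three}
  Let $w_0\in[1/3,1]$, $w_1\geq1$, $w_2\geq3$ be real numbers. A point $(\theta_1,\theta_2,\theta_3)$ with $1,\theta_1,\theta_2,\theta_3$ linearly independent over $\Q$ and with $(\hat\omega_0,\hat\omega_1,\hat\omega_2)=(w_0,w_1,w_2)$ exists if and only if
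  \[ w_2\geq2w_1+1,\qquad w_0\geq\frac{w_1}{w_1+2}\,,\qquad 1-\frac1{w_2}\leq w_1(1-w_0)\leq1. \]
\end{theorem}

In the next section we rewrite admissibility as a system of inequalities and derive Theorem \ref{t:pair}. Theorem \ref{t:main} is proved in Sections \ref{sec:tool}--\ref{sec:sufficiency}, and Theorem \ref{t:three} in Section \ref{sec:three}.


\section{A complete family of transference inequalities} \label{sec:family}

The set $\cZ$ has a symmetry which corresponds to transposition. Put $a_{d-j}^\ast=b_j$ for $j\in J$, and construct the set $\cZ^\ast$ from this tuple with the roles of $m$ and $n$ interchanged. The map
\begin{equation} \label{eq:iota}
  \iota(\xi,\eta)=(d-\xi,\ \eta-\xi+m)
\end{equation}
sends $\cZ$ onto $\cZ^\ast$ and interchanges the superscripts $+$ and $-$. It sends a supporting line of slope $p$ to a supporting line of slope $1-p$. So the two tuples are admissible simultaneously.

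We shall also use the following observation. If $\eta=\lambda(\xi)$ is a line of slope $p$, then
\begin{equation} \label{eq:above}
  A_l^+\text{ is not below this line}\iff\lambda(l)+\kappa(a_l)\big(p-\lambda(l)\big)\leq a_l,
\end{equation}
and equality on the right means that $A_l^+$ is on the line. To see this, multiply the inequality $\lambda(l)+\vartheta(a_l)p\leq(1+\vartheta(a_l))a_l$ by $1-\kappa(a_l)$.

\begin{lemma} \label{l:slopes}
  Let $(a_j)_{j\in J}$ be admissible. If $m\in J$, then $a_m\geq1/2$. Through each $A_j$, $j\in J$, there passes a supporting line whose slope $p$ satisfies
  \begin{equation} \label{eq:slopes}
    1-b_j\leq p\leq a_j.
  \end{equation}
  If $a_j>0$ and $b_j>0$, then moreover $0<p<1$.
\end{lemma}

\begin{proof}
  Let $a_j,b_j>0$ and take any supporting line through $A_j$. The points $A_0$ and $A_d$ give $p\geq a_j/j>0$ and $1-p\geq b_j/(d-j)>0$. The inequality $p\leq a_j$ is now trivial if $a_j\geq1$, and otherwise it is forced by $A_j^+$. By symmetry $1-p\leq b_j$. Since $b_m=a_m>0$, for $j=m$ we get $a_m\geq1/2$.

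  If $a_j=0$, then $j<m$ and $b_j\geq1$, so it suffices to check that the line $\eta=0$ is supporting. Only the points $A_l^-$ with $b_l<1$ need attention. For them $l\geq m$, and the ordinate is at least $a_l-(1-b_l)$. This is nonnegative, because $a_l\geq1$ if $l>m$, and $a_m=b_m\geq1/2$. The case $b_j=0$ is symmetric.
\end{proof}

It turns out that for the full family of exponents all relations follow from relations between three neighbours. Put $a_0=0$, $a_d=n$, $b_0=m$, $b_d=0$.

\begin{theorem} \label{t:inequalities}
  A tuple $(a_1,\ldots,a_{d-1})$ with $a_j\geq\max(0,j-m)$ is admissible if and only if for each $j=1,\ldots,d-1$ there is a real $p$ such that
  \begin{gather}
    \max(a_j-a_{j-1},\,1-b_j)\leq p\leq\min(a_{j+1}-a_j,\,a_j), \label{eq:local_1} \\
    \big(1-\kappa(a_{j-1})\big)a_j-a_{j-1}\leq\big(1-2\kappa(a_{j-1})\big)p, \label{eq:local_2} \\
    \big(1-\kappa(b_{j+1})\big)b_j-b_{j+1}\leq\big(1-2\kappa(b_{j+1})\big)(1-p). \label{eq:local_3}
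  \end{gather}
  In particular, the joint spectrum of $(a_1(\Theta),\ldots,a_{d-1}(\Theta))$ is semialgebraic.
\end{theorem}

\begin{proof}
  Let $\lambda_j$ be the line of slope $p$ through $A_j$, and put $A_0^+=A_0$, $A_d^-=A_d$. By \eqref{eq:above} and symmetry, the inequalities say that \eqref{eq:slopes} holds and that none of $A_{j-1}$, $A_{j+1}$, $A_{j-1}^+$, $A_{j+1}^-$ is below $\lambda_j$. So they are necessary by Lemma \ref{l:slopes}.

  Conversely, suppose they hold. Then \eqref{eq:slopes} shows that $a_m\geq1/2$ and that $A_j^\pm$ are not below $\lambda_j$. Comparing values at $j$ and $j+1$, we see that $\lambda_j\leq\lambda_{j+1}$ on $[j+1,\infty)$ and $\lambda_{j+1}\leq\lambda_j$ on $(-\infty,j]$. Each of the points $A_l$, $A_l^+$, $A_{l+1}^-$, $A_{l+1}$ has abscissa in $[l,l+1]$ and is not below $\lambda_l$ or $\lambda_{l+1}$, whenever these lines are defined. Hence it is not below any $\lambda_j$.
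\end{proof}

Let us now derive Theorem \ref{t:pair} from Theorem \ref{t:main}. Let $m,n\geq2$, $J=\{1,d-1\}$, and
\[ a_1=\frac1{1+\gamma}\,,\qquad b_{d-1}=\frac1{1+\gamma^\ast}\,,\qquad\text{where }\ \gamma\geq\frac mn\,,\ \ \gamma^\ast\geq\frac nm\,. \]
Then $m\notin J$, $A_1^-=A_1$ and $A_{d-1}^+=A_{d-1}$. So $\cZ$ consists of two collinear triples, $A_0,A_1,A_1^+$ and $A_{d-1}^-,A_{d-1},A_d$.

If $\gamma<\infty$, then $A_1$ is interior to the segment $A_0A_1^+$, and a supporting line through $A_1$ can only be $\eta=a_1\xi$. If $\gamma=\infty$, this line is supporting anyway. The point $A_d$ is not below it, since $\gamma\geq m/n$. Thus the condition at $A_1$ is that the point
\[ A_{d-1}^-=
   \begin{cases}
     (d-1-\gamma^\ast,\ n-\gamma^\ast), & \gamma^\ast\leq1, \\
     (d-1-1/\gamma^\ast,\ n-1), & \gamma^\ast\geq1,
   \end{cases} \]
satisfies $(1+\gamma)\eta\geq\xi$. This is the second inequality of \eqref{eq:german}. By symmetry, the condition at $A_{d-1}$ is the first one.

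Finally, given $\gamma\geq m/n$, define $\gamma^\ast$ by equality in the first inequality. Its right-hand side increases with $\gamma$ and equals $n/m$ at $\gamma=m/n$, so $\gamma^\ast\geq n/m$. The line $A_{d-1}A_d$ now passes through $A_1^+$ and has slope $1-b_{d-1}\geq n/d\geq a_1$. The abscissa of $A_1^+$ is at most $2$, and that of $A_{d-1}^-$ is at least $d-2\geq2$. Hence $A_{d-1}^-$ is not below the line $\eta=a_1\xi$, and the second inequality holds too. So Theorem \ref{t:pair} follows from Theorem \ref{t:main}.


\section{Main tool: the polygon of minima} \label{sec:tool}

From now on, the constants in $O(1)$ and $\ll$ depend only on $d$. We interpolate the sums $F_j$ linearly, setting $F_0=0$ and
\[ F(\Theta;\xi,q)=F_l(\Theta;q)+(\xi-l)L_{l+1}(\Theta;q)\qquad\text{for }\ l\leq\xi\leq l+1. \]
This is a convex function of $\xi\in[0,d]$. The unit ball of the norm
\[ \|(\vec x,\vec y)\|_q=\max\big(|\vec x|,\ e^q|\Theta\vec x-\vec y|\big) \]
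is $\Pi_\Theta(q)$. We first collect some standard facts. For a matrix $\Xi$ we denote by $|\Xi|$ the largest absolute value of its entries.

\begin{lemma} \label{l:basic}
  The following holds for all $q\geq0$.
  \begin{enumerate}[\upshape(a)]
    \item $0\leq L_1(q)\leq\ldots\leq L_d(q)\leq q$ and $F_d(q)=nq+O(1)$.
    \item $0\leq L_i(q')-L_i(q)\leq q'-q$ for $q'\geq q$.
    \item $F(\tr\Theta;d-\xi,q)=F(\Theta;\xi,q)-(\xi-m)q+O(1)$.
    \item $|L_i(\Theta+\Xi;q)-L_i(\Theta;q)|\leq\ln(1+me^q|\Xi|)$.
    \item If $D$ is a positive integer and $D\Theta$ is an integer matrix, then
          \[ |L_i(\Theta+\Xi;q)-L_i(\Xi;q)|\leq\ln D. \]
    \item Adding a zero column to a matrix adds the term $0$ to the list of the numbers $L_i(q)$. Adding a zero row adds the term $q$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Every nonzero integer point has norm at least $1$. The points $(\vec 0,\vec e_i)$, together with points $(\vec e_t,\vec y)$ such that $|\Theta\vec e_t-\vec y|\leq1/2$, give $d$ independent integer points of norm at most $e^q$. The formula for $F_d$ is Minkowski's theorem on successive minima. This proves (a). Statements (b) and (d) follow by comparing norms. In (f) the parallelepiped is replaced by its product with $[-1,1]$ or with $[-e^{-q},e^{-q}]$.

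  For (c) we use Mahler's theorem \cite{mahler}: the product of the $i$-th minimum of a symmetric convex body and the $(d+1-i)$-th minimum of its polar lies between $1$ and $d!$. The identity
  \[ \langle\vec x,\vec x'\rangle-\langle\vec y,\vec y'\rangle=\langle\vec x,\vec x'-\tr\Theta\vec y'\rangle+\langle\Theta\vec x-\vec y,\vec y'\rangle \]
  shows that the polar of $\Pi_\Theta(q)$ w.r.t. this unimodular pairing lies between $d^{-1}e^q\Pi_{\tr\Theta}(q)$ and $e^q\Pi_{\tr\Theta}(q)$. Hence $L_i(\Theta;q)+L_{d+1-i}(\tr\Theta;q)=q+O(1)$, and (c) follows from (a).

  For (e), the map $(\vec x,\vec y)\mapsto(D\vec x,D\vec y+D\Theta\vec x)$ embeds $\Z^d$ into itself, and the norm of the image w.r.t. $\Theta+\Xi$ is $D$ times the norm of $(\vec x,\vec y)$ w.r.t. $\Xi$. This gives one inequality. The other is obtained in the same way with $-\Theta$ in place of $\Theta$.
\end{proof}

The next statement goes back to Schmidt and Summerer \cite{SS_parametric}.

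\begin{lemma} \label{l:gap}
  Suppose that $L_l(q)<L_{l+1}(q)$ for all $q$ in an open interval $I\subset(0,\infty)$. Then on the closure of $I$ we have $F_l=G+O(1)$, where $G$ is the maximum of finitely many linear functions with nonnegative integer slopes. If $l=m$ and all these slopes are zero, then $\Theta$ is rational.
\end{lemma}

\begin{proof}
  For $q\in I$ the integer points of norm less than $e^{L_{l+1}(q)}$ span an $l$-dimensional subspace. By continuity this subspace is locally constant, so it is one and the same subspace $V$ for all $q\in I$. Choose a basis of $V\cap\Z^d$, apply to it the map $(\vec x,\vec y)\mapsto(\vec x,e^q(\Theta\vec x-\vec y))$, and let $e^{G(q)}$ be the largest absolute value of the $l\times l$ minors of the resulting $d\times l$ matrix. By Minkowski's theorem, applied in the image of $V$, we have $F_l=G+O(1)$. A minor which involves $h$ of the last $n$ rows equals $ce^{hq}$ with $c$ independent of $q$. So $G$ has the required form.

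  If $l=m$ and all minors with $h\geq1$ vanish, then $V=\{\vec y=\Theta\vec x\}$. Since $V$ is rational, so is $\Theta$.
\end{proof}

We now come to the source of the points $A_l^\pm$. A bound for the polygon at an integer abscissa, if it holds for \emph{all} $q$, implies a bound at a certain larger abscissa, in general a fractional one. For $l=1$ this is in essence the argument behind Theorem \ref{t:german}; compare also its parametric version in \cite{marnat}.

\begin{lemma} \label{l:key}
  Let $1\leq l\leq d-1$, $0<a<1$, and suppose that $F_l(q)\leq aq+C$ for all $q\geq0$. Then for all $q\geq0$
  \[ F\big(l+\vartheta(a),q\big)\leq\big(1+\vartheta(a)\big)aq+2C+O(1). \]
\end{lemma}

\begin{proof}
  Fix $q$ and put $\delta=L_{l+1}(q)-L_l(q)$, so that $0\leq\delta\leq q$. We claim that
  \begin{equation} \label{eq:key}
    F_l(q)+\kappa(a)\delta\leq aq+C+O(1).
  \end{equation}
  This is trivial if $\delta=0$. Otherwise, by Lemma \ref{l:basic}(b), Lemma \ref{l:gap} applies on $(q-\delta,q+\delta)$. Let $h$ be the slope of a linear function which realizes the maximum $G(q)$. If $h=0$, then $G(q-\delta)\geq G(q)$, whence
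  \[ F_l(q)\leq a(q-\delta)+C+O(1). \]
  If $h\geq1$, then $G(q+\delta)\geq G(q)+\delta$, whence
  \[ F_l(q)+\delta\leq a(q+\delta)+C+O(1). \]
  As $\kappa(a)=\min(a,1-a)$, either inequality implies \eqref{eq:key}.

  All the $L_i$ are nonnegative, so $\delta\geq L_{l+1}(q)-F_l(q)$. Therefore
  \[ \big(1-\kappa(a)\big)F_l(q)+\kappa(a)L_{l+1}(q)\leq aq+C+O(1). \]
  It remains to divide by $1-\kappa(a)\geq1/2$ and to note that $C\geq F_l(0)\geq0$.
\end{proof}


\section{Proof of Theorem \ref{t:main}(i)}

Put $a_j=a_j(\Theta)$ and consider the function
\[ \phi(\xi)=\limsup_{q\to\infty}\frac{F(\Theta;\xi,q)}{q}\,,\qquad0\leq\xi\leq d. \]
It is convex. By Lemma \ref{l:basic}(a) it is Lipschitz and $\phi(\xi)\geq\max(0,\xi-m)$. Its graph passes through $A_0$, $A_d$ and all the points $A_j$.

We claim that no point $A_l^+$ lies below this graph. We may assume that $0<a_l<1$, for otherwise $A_l^+=A_l$. For each $a\in(a_l,1)$ the hypothesis of Lemma \ref{l:key} holds with some $C$, so $\phi(l+\vartheta(a))\leq(1+\vartheta(a))a$. Letting $a\to a_l$ we get the claim.

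By Lemma \ref{l:basic}(c), the map \eqref{eq:iota} sends the graph of $\phi$ to the analogous graph for $\tr\Theta$. Applying the claim to $\tr\Theta$, we see that no point $A_l^-$ lies below the graph of $\phi$ either. Hence a line supporting the convex function $\phi$ at $\xi=j$ is a supporting line for $\cZ$ through $A_j$.

Finally, suppose that $a_m=0$. Then $F_m(q)=o(q)$, and Lemma \ref{l:basic}(a) gives $L_{m+1}(q)=q-o(q)$. So Lemma \ref{l:gap} applies with $l=m$ on a ray. Since $G(q)=o(q)$, all the slopes are zero, and $\Theta$ is rational. This contradiction completes the proof.


\section{A family of rational matrices}

The matrices in Theorem \ref{t:main}(ii) will be built from infinitely many small rational perturbations. Each of them respects all the prescribed upper bounds and attains one of them.

\begin{proposition} \label{p:block}
  Let $(a_l)_{l\in J}$ be admissible, and let $j\in J$ be such that $a_j>0$, $b_j>0$. Then there are rational $n\times m$ matrices $\Xi_N$, $N=1,2,\ldots$, tending to zero, such that with $Q=N\ln2$ we have
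  \begin{align}
    F_l(\Xi_N;q) & \leq a_lq+O(1)\qquad\text{for all }\ l\in J,\ q\geq0, \label{eq:block_upper} \\
    F_j(\Xi_N;Q) & \geq a_jQ-O(1). \label{eq:block_lower}
  \end{align}
\end{proposition}

\begin{proof}
  \textit{Step 1. The parameters.}
  Let $\eta=\lambda(\xi)$ be a supporting line through $A_j$ as in Lemma \ref{l:slopes}, and let $p\in(0,1)$ be its slope. In view of the symmetry \eqref{eq:iota} and Lemma \ref{l:basic}(c), we may assume that $p\geq1/2$.

  Let $k$ be the least integer with $\lambda(k)>0$, and let $k'$ be the greatest integer with $\lambda(k')>k'-m$. Since $\lambda(0)\leq0$, $\lambda(d)\leq d-m$ and $a_j,b_j>0$, we have $1\leq k\leq j\leq k'\leq d-1$. Next, $\lambda(m)\geq a_j$ if $j\leq m$, and $\lambda(m)\geq b_j$ if $j\geq m$. So $\lambda(m)>0$, whence $k\leq m\leq k'$. Put
  \[ m'=m-k+1,\qquad n'=k'-m+1,\qquad f=\lambda(k),\qquad g=\lambda(k')-k'+m. \]
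  Then $0<f\leq p$, $0<g\leq1-p\leq p$, and
  \begin{equation} \label{eq:balance}
    f+(m'-1)p=\lambda(m)=g+(n'-1)(1-p).
  \end{equation}
  Define positive numbers $s_1,\ldots,s_{m'}$ and $r_1,\ldots,r_{n'}$ as follows:
  \begin{align*}
    & \text{if }f+p\leq1: && (s_t)=(p,\ldots,p,f), && (r_i)=(g,1-p,\ldots,1-p); \\
    & \text{if }f+p>1: && (s_t)=(p,\ldots,p), && (r_i)=(g,1-p,\ldots,1-p,1-f).
  \end{align*}
  Short tuples cause no trouble. In the second case \eqref{eq:balance} shows that $n'\geq2$. In the first case it shows that either $m',n'\geq2$ or $m'=n'=1$. If $m'=n'=1$, then $k=k'=j$, so \eqref{eq:slopes} gives $f=p$ and $g=1-p$, and \eqref{eq:balance} gives $f=g=p=1/2$. Thus in all cases
  \begin{equation} \label{eq:lengths}
    \sum_{t=1}^{m'}s_t=\sum_{i=1}^{n'}r_i,\qquad s_1=\max_ts_t=p,\qquad r_1=g,\qquad r_i\geq1-p\ \ (i\geq2).
  \end{equation}
  The pair $(s_{m'},r_{n'})$ equals $(f,1-p)$ in the first case and $(p,1-f)$ in the second. Put
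  \[ \alpha=\frac{s_{m'}}{s_{m'}+r_{n'}}\,,\qquad\beta=\frac{g}{g+p}\,. \]
  We have $\alpha=f/(1+f-p)\leq1/2$ in the first case, $\alpha=p/(1+p-f)>1/2$ in the second, and always $\beta\leq1/2$. It follows by substitution that
  \begin{equation} \label{eq:alpha_beta}
    f+\kappa(\alpha)(p-f)=\alpha,\qquad g+\kappa(\beta)(1-p-g)=\beta.
  \end{equation}
  The function $a\mapsto a-\kappa(a)(p-f)$ is strictly increasing, because $0\leq p-f<1$. It equals $f$ at $a=\alpha$. If $k\in J$, then by \eqref{eq:above} it is at least $f$ at $a=a_k$. Together with the symmetric argument this gives
  \begin{equation} \label{eq:ends}
    \alpha\leq a_k\ \text{ if }k\in J,\qquad\qquad\beta\leq b_{k'}\ \text{ if }k'\in J.
  \end{equation}

  \smallskip
  \textit{Step 2. The matrix.}
  For $0\leq t\leq m'$ and $1\leq i\leq n'+1$ put
  \[ v_t=\lfloor N(s_1+\ldots+s_t)\rfloor,\qquad u_i=\lfloor N(r_1+\ldots+r_{i-1})\rfloor. \]
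  Then $v_0=u_1=0$ and $v_{m'}=u_{n'+1}$. Consider the $n'\times m'$ matrix of rank one
  \[ H=\big(2^{u_i-v_t}\big)_{1\leq i\leq n',\ 1\leq t\leq m'}. \]
  If $r_1+\ldots+r_{i-1}\geq s_1+\ldots+s_t$, then the entry $2^{u_i-v_t}$ is an integer for all $N$. Otherwise it tends to zero as $N\to\infty$. Replace the entries of the first kind with zeros, and add $k-1$ zero columns and $d-1-k'$ zero rows. The resulting $n\times m$ matrix is $\Xi_N$. It is rational and tends to zero. By Lemma \ref{l:basic}(e),(f), the list of the numbers $L_i(\Xi_N;q)$ is
  \begin{equation} \label{eq:list}
    \underbrace{0,\ldots,0}_{k-1},\ \ L_1(H;q),\ldots,L_{m'+n'}(H;q),\ \ \underbrace{q,\ldots,q}_{d-1-k'}.
  \end{equation}

  Put $\vec u=\tr{(2^{u_1}\ \ldots\ 2^{u_{n'}})}$, so that $H\vec x=\big(\sum_t2^{-v_t}x_t\big)\vec u$. We use two groups of integer points $(\vec x,\vec y)\in\Z^{m'}\times\Z^{n'}$.

  For $1\leq t\leq m'$ take $\vec x=2^{v_t-v_{t-1}}\vec e_t-\vec e_{t-1}$, where $\vec e_0=\vec 0$. Then $H\vec x$ equals $\vec u$ if $t=1$, and $\vec 0$ otherwise. So we get an integer point $\vec z_t=(\vec x,H\vec x)$ with
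  \begin{equation} \label{eq:exact_points}
    |\vec x|\ll e^{Qs_t},\qquad H\vec x-\vec y=\vec 0.
  \end{equation}

  For $1\leq i\leq n'$ choose $t$ with $v_{t-1}\leq u_{i+1}\leq v_t$ and take $\vec x=2^{v_t-u_{i+1}}\vec e_t$. For $i=n'$ we choose $t=m'$, so that $|\vec x|=1$. The last $n'-i$ coordinates of $H\vec x=2^{-u_{i+1}}\vec u$ are integers. Hence there is an integer point $\vec z_i'=(\vec x,\vec y)$ with $H\vec x-\vec y=2^{-u_{i+1}}\tr{(2^{u_1}\ \ldots\ 2^{u_i}\ 0\ \ldots\ 0)}$. For this point
  \begin{equation} \label{eq:approximate_points}
    |\vec x|\ll e^{Qp},\qquad|H\vec x-\vec y|\ll e^{-Qr_i}.
  \end{equation}
  The vectors $\vec x$ of the first group are linearly independent, and so are the vectors $H\vec x-\vec y$ of the second. Therefore all $m'+n'$ points are linearly independent.

  \smallskip
  \textit{Step 3. The lower bound.}
  Let $q=Q$. By \eqref{eq:lengths}, \eqref{eq:exact_points} and \eqref{eq:approximate_points}, the point $\vec z_1'$ has norm $\ll e^{(1-g)Q}$, and all the other points have norm $\ll e^{pQ}$. In view of \eqref{eq:list},
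  \[ L_{k'}(\Xi_N;Q)\leq pQ+O(1),\qquad L_{k'+1}(\Xi_N;Q)\leq(1-g)Q+O(1). \]
  Subtracting the last $d-j$ terms from $F_d=nQ+O(1)$, we obtain
  \[ F_j(\Xi_N;Q)\geq\big(n-(k'-j)p-(1-g)-(d-1-k')\big)Q-O(1). \]
  The coefficient of $Q$ equals $\lambda(k')-(k'-j)p=a_j$. This proves \eqref{eq:block_lower}.

  \smallskip
  \textit{Step 4. The upper bounds.}
  The points $\vec z_{n'}'$ and $\vec z_{m'}$ show that for all $q\geq0$
  \[ L_1(H;q)\leq\min\big(\max(0,q-Qr_{n'}),\ Qs_{m'}\big)+O(1)\leq\alpha q+O(1). \]
  For the transposed matrix we have $\tr H\vec y=\langle\vec u,\vec y\rangle\,\tr{(2^{-v_1}\ \ldots\ 2^{-v_{m'}})}$. If $\vec y=\vec e_1$, then $|\tr H\vec y|\ll e^{-Qp}$. If $\vec y=2^{u_2}\vec e_1-\vec e_2$, where $\vec e_2=\vec 0$ in case $n'=1$, then $|\vec y|\ll e^{Qg}$ and $\langle\vec u,\vec y\rangle$ equals $0$ or $2^{v_{m'}}$, so $\tr H\vec y$ is an integer vector. Hence
  \[ L_1(\tr H;q)\leq\min\big(\max(0,q-Qp),\ Qg\big)+O(1)\leq\beta q+O(1). \]
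  Taking the zero columns and rows into account, we get for all $q\geq0$
  \begin{equation} \label{eq:two_ends}
    F_k(\Xi_N;q)\leq\alpha q+O(1),\qquad F_{d-k'}(\tr\Xi_N;q)\leq\beta q+O(1).
  \end{equation}

  Now let $l\in J$. If $l<k$ or $l>k'$, then $F_l(\Xi_N;q)=\max(0,l-m)q+O(1)$ by \eqref{eq:list}, and \eqref{eq:block_upper} holds. If $l=k$ or $l=k'$, then \eqref{eq:block_upper} follows from \eqref{eq:two_ends}, \eqref{eq:ends} and Lemma \ref{l:basic}(c).

  It remains to treat $k<l<k'$. The first equality in \eqref{eq:alpha_beta} says that $(1+\vartheta(\alpha))\alpha=\lambda(k+\vartheta(\alpha))$. The second says the same about $\beta$ and the image of our line under \eqref{eq:iota}. So Lemma \ref{l:key}, applied to both inequalities \eqref{eq:two_ends}, and Lemma \ref{l:basic}(c) give
  \[ F(\Xi_N;\xi,q)\leq\lambda(\xi)q+O(1)\qquad\text{for }\ \xi=k+\vartheta(\alpha)\ \text{ and }\ \xi=k'-\vartheta(\beta). \]
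  The number $l$ lies between these two values, since $\vartheta\leq1$. By convexity in $\xi$,
  \[ F_l(\Xi_N;q)\leq\lambda(l)q+O(1)\leq a_lq+O(1).\qedhere \]
\end{proof}


\section{Proof of Theorem \ref{t:main}(ii)} \label{sec:sufficiency}

We combine the perturbations by Khintchine's method of constructing singular matrices \cite{khintchine}, in the form of a category argument. A related modification of that method was used by Agin and Weiss \cite{agin_weiss} for the Dirichlet spectrum.

Fix an admissible tuple $(a_l)_{l\in J}$ and a rational matrix $\Theta_0$ in the given open set. For the zero matrix $F_l(q)=\max(0,l-m)q$. So by Lemma \ref{l:basic}(e) there is a constant $C_0>0$ such that $\Theta_0$ belongs to the set $\cR$ of rational matrices $\Theta$ satisfying
\begin{equation} \label{eq:good}
  F_l(\Theta;q)<a_lq+\sqrt q+C_0\qquad\text{for all }\ l\in J,\ q\geq0.
\end{equation}
Let $\cX$ be the closure of $\cR$ in the space of real matrices. By Lemma \ref{l:basic}(d), all $\Theta\in\cX$ satisfy the non-strict version of \eqref{eq:good}. Hence
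\begin{equation} \label{eq:upper_on_X}
  \max(0,l-m)\leq a_l(\Theta)\leq a_l\qquad\text{for all }\ \Theta\in\cX,\ l\in J.
\end{equation}

\begin{lemma} \label{l:stay}
  Let $\Theta\in\cR$, and let $\Xi_N\to0$ be rational matrices satisfying \eqref{eq:block_upper}. Then $\Theta+\Xi_N\in\cR$ for all large $N$.
\end{lemma}

\begin{proof}
  Let $D$ be a common denominator of the entries of $\Theta$. By Lemma \ref{l:basic}(e),
  \[ F_l(\Theta+\Xi_N;q)\leq a_lq+d\ln D+O(1). \]
  This gives \eqref{eq:good} for $q\geq q_0$, where $q_0$ does not depend on $N$. On the compact interval $[0,q_0]$ the functions $F_l(\Theta+\Xi_N;q)$ converge uniformly to $F_l(\Theta;q)$, by Lemma \ref{l:basic}(d). So for large $N$ the strict inequalities \eqref{eq:good} persist there too.
\end{proof}

We exhibit two countable families of open dense subsets of $\cX$.

First, let $j\in J$ with $a_j,b_j>0$, and let $T$ be a positive integer. The set
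\[ \mathcal U_{j,T}=\Big\{ \Theta\in\cX \,\Big|\ F_j(\Theta;q)>a_jq-\sqrt q\ \text{ for some }q>T \Big\} \]
is open in $\cX$. Take any $\Theta\in\cR$ and the matrices $\Xi_N$ of Proposition \ref{p:block}. For large $N$ we have $\Theta+\Xi_N\in\cR$, and by \eqref{eq:block_lower} and Lemma \ref{l:basic}(e)
\[ F_j(\Theta+\Xi_N;Q)\geq a_jQ-d\ln D-O(1)>a_jQ-\sqrt Q. \]
So $\mathcal U_{j,T}$ is dense.

Second, for a nonzero polynomial $P$ in $mn$ variables with integer coefficients put
\[ \mathcal W_P=\big\{ \Theta\in\cX \,\big|\ P(\Theta)\neq0 \big\}. \]
This set is open in $\cX$. Let $E$ be a matrix with one entry equal to $1$ and all others zero. By Lemma \ref{l:basic}(a),(f), the list of the numbers $L_i(E/N;q)$ consists of $m-1$ zeros, two numbers with sum $q+O(1)$, and $n-1$ copies of $q$. Therefore
\[ F_m(E/N;q)\leq q/2+O(1),\qquad F_l(E/N;q)=\max(0,l-m)q+O(1)\ \ \text{ for }l\neq m. \]
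Since $a_m\geq1/2$ if $m\in J$, the matrices $E/N$ satisfy \eqref{eq:block_upper}. By Lemma \ref{l:stay}, we can add $1/N$ to any one entry of a matrix from $\cR$ without leaving $\cR$, provided $N$ is large. Do this to all $mn$ entries in turn. At each step choose $N$ so that $P$, after the entries already treated are substituted, remains a nonzero polynomial in the other variables. This excludes only finitely many $N$. We end with a matrix in $\cR\cap\mathcal W_P$ arbitrarily close to the initial one. So $\mathcal W_P$ is dense. The same perturbations show that $\cX$ has no isolated points.

By Baire's theorem, the intersection of all the sets $\mathcal U_{j,T}$ and $\mathcal W_P$ has uncountably many points in each neighbourhood of $\Theta_0$. Let $\Theta$ be such a point. Its entries are algebraically independent. If $a_j,b_j>0$, then $a_j(\Theta)\geq a_j$, and \eqref{eq:upper_on_X} gives equality. For the remaining $j\in J$ we have $a_j=\max(0,j-m)$, and \eqref{eq:upper_on_X} gives equality at once. Theorem \ref{t:main} is proved.

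\begin{remark}
  The matrices just constructed are extremely well approximable by rational ones. Our argument does not address the joint spectrum of uniform and ordinary exponents taken together.
\end{remark}


\section{Three-dimensional case. Proof of Theorem \ref{t:three}} \label{sec:three}

Let $m=3$, $n=1$. By \eqref{eq:dictionary} and Theorem \ref{t:main}, we have to decide when the tuple
\[ a_1=\frac1{1+w_2}\,,\qquad a_2=\frac1{1+w_1}\,,\qquad a_3=\frac1{1+w_0} \]
is admissible. We apply Theorem \ref{t:inequalities}. Here $b_1=a_1+2$, $b_2=a_2+1$, $b_3=a_3$, and
\[ \kappa(a_1)=a_1,\qquad\kappa(a_2)=a_2,\qquad\kappa(b_2)=0,\qquad\kappa(b_3)=1-a_3. \]

For $j=1$ the system forces $p=a_1$ and reduces to $2a_1\leq a_2$, that is, to $w_2\geq2w_1+1$.

For $j=3$ it forces $p=1-a_3$. Then \eqref{eq:local_1} reduces to $2a_3-1\leq a_2$, that is, to $w_0\geq w_1/(w_1+2)$. Inequality \eqref{eq:local_2} becomes $w_1(1-w_0)\leq1$, and \eqref{eq:local_3} holds with equality.

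For $j=2$ inequalities \eqref{eq:local_2} and \eqref{eq:local_3} read
\[ p\geq p_0=\frac{w_2a_2-1}{w_2-1}\,,\qquad\qquad(1-w_0)(1-p)\geq a_2. \]
Since $1-p_0=w_1w_2a_2/(w_2-1)$, they have a common solution if and only if
\[ w_1(1-w_0)\geq1-\frac1{w_2}\,, \]
and then $p_0$ is a solution. It remains to check that, given all the conditions found so far, $p_0$ satisfies \eqref{eq:local_1}. Clearly $p_0\leq a_2$. Next,
\[ p_0-(a_2-a_1)=\frac{a_1(a_2-2a_1)}{1-2a_1}\geq0, \]
and $a_2-a_1>0>1-b_2$. Finally, $a_2\geq2a_3-1=(1-w_0)a_3$ gives
\[ 1-p_0\geq\frac{a_2}{1-w_0}=a_2+\frac{w_0a_2}{1-w_0}\geq a_2+w_0a_3=1-(a_3-a_2), \]
so $p_0\leq a_3-a_2$. This proves Theorem \ref{t:three}.


\end{document}
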